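\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\eps}{\epsilon}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\nh}{\nabla^h}
\newcommand{\hn}{\hat\nabla}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Rc}{\mathring{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{Ricci flows on almost hyperbolic three-manifolds}
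\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normalized Ricci flow of a complete three-manifold with sectional curvatures in $[-1-\delta,-1+\delta]$ exists for all time and keeps its curvatures in $[-1-C\delta,-1+C\delta]$, provided $\delta\leq\delta_0$. The constants $\delta_0$ and $C$ are universal. On a closed manifold the flow converges to a hyperbolic metric. This solves the negative pinching problem for the Ricci flow in dimension three, with no assumption on volume, diameter, injectivity radius or integral norms of the curvature.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

\subsection{Space forms via Ricci flows}
Hamilton \cite{Ham} proved that the Ricci flow deforms every closed three-manifold of positive Ricci curvature into a spherical space form. In all dimensions, the same conclusion holds for strictly quarter-pinched positive curvature \cite{BS}.

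For curvature close to $-1$, the known results need global hypotheses. The convergence theorems of Min-Oo \cite{MinOo} and Ye \cite{Ye} involve the diameter, the volume or an integral norm of the traceless Ricci tensor. Integral conditions also appear in the elliptic approach of Hamenst\"adt and J\"ackel \cite{HJ}, which extends unpublished work of Tian. The stability theorems of Li and Yin \cite{LY}, of Schn\"urer, Schulze and Simon \cite{SSS} and of Bamler \cite{Bam1,Bam2} start from a perturbation of a given hyperbolic metric.

\subsection{The negative pinching problem}
The following problem motivated \cite{Ye}. It is recorded in this form in the survey of Farrell and Ontaneda \cite{FO1}.

\begin{prob}\label{prob}
Is there a constant $\delta_0(n)>0$ such that the Ricci flow deforms every metric on a closed $n$-manifold with sectional curvatures in $[-1-\delta_0,-1+\delta_0]$ into an Einstein metric?
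\end{prob}

For $n\geq4$ one cannot expect a hyperbolic limit, by the examples of Gromov and Thurston \cite{GT}. For $n>10$, Farrell and Ontaneda \cite{FO2} found arbitrarily well pinched metrics whose flow does not converge to any negatively curved Einstein metric.

For $n=3$, Perelman's work \cite{Per1,Per2} shows that the manifold carries a hyperbolic metric. It allows surgeries, however, and does not say that the flow of a pinched metric stays smooth or negatively curved. To our knowledge, both questions have remained open.

\subsection{Main result}
We use the normalization
\begin{equation}\label{eq:RF}
\partial_tg=-2E,\qquad E:=\Ric+2g,
\end{equation}
whose fixed points in dimension three are the hyperbolic metrics. All manifolds are smooth and connected. A \emph{solution} is complete and has bounded curvature on compact time intervals.

\begin{thm}\label{thm:main}
There are universal constants $\delta_0>0$ and $C_0$ with the following property. Let $(M,g_0)$ be a complete Riemannian three-manifold with sectional curvatures in $[-1-\delta,-1+\delta]$, where $\delta\leq\delta_0$. Then the solution of \eqref{eq:RF} starting at $g_0$ exists for all $t\geq0$, and its sectional curvatures stay in $[-1-C_0\delta,-1+C_0\delta]$.
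\end{thm}

\begin{cor}\label{cor:closed}
If in addition $M$ is closed, then $g_t$ converges smoothly and exponentially fast to a hyperbolic metric. In particular, Problem \ref{prob} has a positive answer for $n=3$.
\end{cor}

The proofs use neither surgery nor geometrization.

\begin{rmk}
The letters $c,C$ denote positive universal constants which may change from line to line, and $X=O(Y)$ means $|X|\leq CY$. Dependence on a parameter is shown by a subscript. We write $\|\cdot\|$ for the supremum norm in space.
\end{rmk}

For noncompact $M$ the pinching need not improve. Consider on $\mathbb{R}^3$ the homogeneous metrics
\begin{equation}\label{eq:soliton}
db^2+e^{2\alpha b}dx^2+e^{2\beta b}dy^2,\qquad \alpha^2+\beta^2=2 .
\end{equation}
Here $E$ is diagonal, with eigenvalues $0$, $\beta(\beta-\alpha)$ and $\alpha(\alpha-\beta)$. The flow only rescales $x$ and $y$, so these metrics are solitons (see \cite{Lau}) and $|E|$ is constant in time. They are arbitrarily well pinched when $\alpha,\beta$ are near $1$.

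\subsection{A sketch of the proof}
The maximum principle only bounds $\|E\|$ by a growing exponential. The solitons show that there is no decay to offset the nonlinear terms, so an error of any fixed order in $\|E\|$ could accumulate over long times. We rule this out by \emph{two key results}.

\begin{enumerate}
\item[(I)] \textbf{Theorem \ref{thm:average}} says that as long as the flow stays pinched, an average of $|E|^2$ against heat which has already travelled far is bounded by the initial value of $\|E\|^2$, up to a small error. The error does not grow with time.
\item[(II)] \textbf{Theorem \ref{thm:liouville}} says that a bounded ancient solution of the linearized flow on $\HH$ vanishes if these averages are as small as (I) predicts.
\end{enumerate}
If $\|E\|$ could grow by an arbitrarily large factor, then rescaling $E$ would produce an ancient solution contradicting (II).

\subsection{Discussion}
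The strategy comes from the proof of the Schoen--Li--Wang conjecture for $n\geq3$ by Lemm and Markovic \cite{LM}. They estimate the tension field of a harmonic map flow by integrating its square against the heat kernel. Heat travels ballistically in hyperbolic space, and their Sector Lemma shows that at most of the points it visits, the initial map behaves like an exact homogeneous solution, namely the extension of a linear map. Control at most points then gives control at every point.

Here $E$ takes the place of the tension field, and the solitons \eqref{eq:soliton} take the place of the linear maps. Three things change. The function $|E|^2$ is not a subsolution of the heat equation. There is no boundary map whose differentiability would supply the homogeneous models. Finally, the heat moves in the unknown geometry itself. We therefore introduce a \emph{defect} $D$, which measures the failure of the metric to be one of the solitons. The Soliton Lemma \ref{lm:soliton} controls $D$ if the heat is ballistic, and the Ballistic Lemma \ref{lm:ballistic} says that the heat is ballistic if $D$ is controlled. A small factor closes this loop.

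Several other ingredients are borrowed. Monotone integrals against conjugate heat flows are due to Perelman \cite{Per1}. Comparing the logarithmic gradient of a diffusion with a Busemann field is familiar from entropy theory, see \cite{Led}. The role of cusp deformations as neutral modes, and the use of space-time square integrals to handle them, appear in \cite{Bam1}, following Koch and Lamm \cite{KL}. Our sum of squares is a weighted form of Koiso's identity \cite{Koi}.

The constant $\delta_0$ comes from a compactness argument and is not explicit. We make no claim about negatively curved metrics which are far from constant curvature.

\section{Preliminaries}

\subsection{The evolution of $E$}
Let $V=\tr E=R+6$. The contracted Bianchi identity reads $\Dv E=\frac12dV$. If $E_1,E_2,E_3$ are the eigenvalues of $E$, the principal sectional curvatures are $-1+V/2-E_k$. Hence $\|E\|$ and $\sup|\sec+1|$ agree up to a universal factor.

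Write $(\Rc k)_{ij}=R_{ipjq}k^{pq}$, with the sign for which $\Rc g=\Ric$. The evolution of the Ricci tensor \cite{Ham} gives
\begin{equation}\label{eq:E}
\partial_tE=\Delta E+2\Rc E-2E^2 .
\end{equation}
Evaluating $W:=2\ip{\Rc E}{E}$ in an eigenframe, we get
\begin{equation}\label{eq:E2}
\begin{aligned}
(\partial_t-\Delta)|E|^2&=-2\big(|\nabla E|^2-W\big),\\
W=W(E)&=(2-V)(|E|^2-V^2)-12\det E .
\end{aligned}
\end{equation}

\subsection{Koiso's inequality}
For a compactly supported symmetric $2$-tensor $k$, integration by parts gives \cite{Koi}
\[
\int|\nabla k|^2=\int\Big(\tfrac12|d^\nabla k|^2+|\Dv k|^2+\ip{\Rc k}{k}-\ip{\Ric}{k^2}\Big).
\]
In dimension three it follows that
\begin{equation}\label{eq:koiso}
\int|\nabla k|^2\geq\int\Big((3-C\|E\|)|k|^2-(\tr k)^2\Big).
\end{equation}

\subsection{Existence and derivative estimates}
\begin{prop}\label{prop:standard}
A complete metric of bounded curvature is the initial value of a unique maximal solution of \eqref{eq:RF}, which continues as long as $\|E\|$ stays bounded. While $\|E\|\leq1$, we have $\|E(t)\|\leq e^{Ct}\|E(0)\|$, and for $t\geq1$,
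\begin{equation}\label{eq:shi}
\|\nabla^kE(t)\|\leq C_k\sup_{[t-1,t]}\|E\| .
\end{equation}
\end{prop}

Existence, continuation and bounds on the derivatives of the curvature are due to Shi \cite{Shi}, and uniqueness to Chen and Zhu \cite{CZ}. The exponential bound is the maximum principle for \eqref{eq:E2}. Given Shi's bounds, \eqref{eq:shi} is the interior Schauder estimate for \eqref{eq:E}, viewed as a linear system for $E$ in exponential charts.

\section{Statement of two key results and proof of main result}

\subsection{An averaged estimate which is uniform in time}
\begin{defn}
An \emph{$\eps$-flow} is a solution of \eqref{eq:RF} on $M\times[t_0,t_1]$, where $M$ is a simply connected three-manifold, such that $|E|+|\nabla E|\leq\eps$ and every $\nabla^kE$ is bounded.
\end{defn}

Whenever we speak of an $\eps$-flow, $\eps$ is assumed to be below a small universal constant. No estimate depends on the bounds for the higher derivatives or on $t_1-t_0$.

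\begin{thm}\label{thm:average}
There are universal constants $C_1,C_2$ such that for every $\eps$-flow and every $\psi\in C_c^\infty(M)$ we have, at time $t_1$,
\[
\int|E|^2\psi^2\leq\|E(t_0)\|^2\int\psi^2+C_1\eps^2\int\Big(|\nabla\psi|^2-(1-C_2\eps)\psi^2\Big).
\]
\end{thm}

The bottom of the spectrum of $\HH$ is $1$. If $\psi^2$ is the heat kernel of $\HH$ at a large time $\tau$, then $\int(|\nabla\psi|^2-\psi^2)=O(1/\tau)$, see Appendix \ref{app:heat}.

\subsection{A Liouville theorem}
\begin{thm}\label{thm:liouville}
Let $h$ be a traceless symmetric $2$-tensor on $\HH\times(-\infty,0]$, bounded together with its derivatives, which solves $\partial_th=\Delta h+2h$. Suppose that for some $A<\infty$,
\begin{equation}\label{eq:hardy}
\int|h(t)|^2\psi^2\leq A\int\big(|\nabla\psi|^2-\psi^2\big)
\end{equation}
for all $t\leq0$ and all $\psi\in C_c^\infty(\HH)$. Then $h=0$.
\end{thm}

\subsection{Proof of main result}
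\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to show that $\|E(t)\|\leq C\|E(0)\|$ on the whole interval of existence whenever $\|E(0)\|$ is small enough. We may assume that $M$ is simply connected.

Suppose this fails. Then there are solutions $g_j$ with $0<\delta_j:=\|E_j(0)\|\leq j^{-2}$, for which $\|E_j\|$ reaches $\eps_j:=j\delta_j$ at a first time $t_j$. Note that $\eps_j\to0$. By Proposition \ref{prop:standard}, we have $t_j\to\infty$ and
\[
\|E_j(1)\|\leq C\eps_j/j,\qquad |\nabla^kE_j|\leq C_k\eps_j\quad\text{on }[1,t_j].
\]
Choose $x_j$ with $|E_j|(x_j,t_j)\geq\eps_j/2$, and use the normal coordinates of $g_j(t_j)$ at $x_j$. They are global by the Cartan--Hadamard theorem. In these coordinates, $g_j(t_j+t)$ converges smoothly on compact subsets of $\mathbb{R}^3\times(-\infty,0]$ to the static hyperbolic metric.

Along a subsequence, $E_j(t_j+t)/\eps_j$ converges smoothly to a tensor $h$, bounded with all its derivatives, and $h\neq0$ at $t=0$. By \eqref{eq:E},
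\[
\partial_th=\Delta h+2h-2(\tr h)g .
\]
The trace satisfies $\partial_t\tr h=\Delta\tr h-4\tr h$. It is bounded and ancient, so it vanishes by the maximum principle.

Fix $t\leq0$ and $\psi$. Apply Theorem \ref{thm:average} on $[1,t_j+t]$ with $\eps=C\eps_j$, divide by $\eps_j^2$ and let $j\to\infty$. This gives \eqref{eq:hardy} with a universal $A$. Theorem \ref{thm:liouville} yields $h=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
We know that $\|E\|\leq C\delta$ for all time. By \eqref{eq:E2} and \eqref{eq:koiso}, for small $\delta_0$,
\[
\frac{d}{dt}\int_M|E|^2\leq\int_M\Big(-2|\nabla E|^2+(4+C\delta)|E|^2-4V^2\Big)\leq-\int_M|E|^2 .
\]
Let $t\geq1$ and $\mu=\|E(t)\|$. Since $|\nabla E|\leq1$ by \eqref{eq:shi}, we have $|E|\geq\mu/2$ on a ball of radius $\mu/2$. Since $e^{-C\delta t}g_0\leq g_t\leq e^{C\delta t}g_0$, this ball has volume at least $c_{g_0}e^{-C\delta t}\mu^3$. Therefore $\mu^5\leq C_{g_0}e^{-(1-C\delta)t}$.

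Thus $E$ decays exponentially, and by \eqref{eq:shi} so do all its derivatives. Integrating \eqref{eq:RF}, we see that $g_t$ converges smoothly and exponentially fast to a metric with $E=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:average}}

We deduce the theorem from two lemmas, which are proved in Sections \ref{sect:soliton} and \ref{sect:ballistic}. Fix an $\eps$-flow.

\subsection{Weights}
In Section \ref{sect:defect} we construct a smooth Busemann function $b(x,t)$ and the defect $D(x,t)$. They satisfy
\begin{equation}\label{eq:preview}
|\nabla b|=1,\qquad |H-2|+|\nabla H|\leq C\eps,\qquad 0\leq D\leq C\eps,
\end{equation}
where $H=\Delta b$. The derivatives of $\xi:=\nabla b$ of all orders are bounded. We call $\xi^\perp$ the \emph{horizontal} bundle. A prime denotes the derivative along $\xi$, and $\nh$ denotes the horizontal gradient.

\begin{defn}
A \emph{weight} is a smooth integrable function $u=e^{-f}$ such that $\nabla^kf$ is bounded for each $k\geq1$. We set
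\[
p=\nh f,\qquad q=f'-H,\qquad Q=|\nabla q|^2+|p|^2+|p|^4+q^4 .
\]
\end{defn}

The quantities $p$ and $q$ vanish for heat which is spread evenly along and across the horospheres. For the heat kernel of $\HH$, the main annulus has width $\sqrt\tau$, and $q$ has size $\tau^{-1/2}$ there. Thus $q^4$ is integrable in time, but $q^2$ is not. It is essential that $q^2$ does not occur in $Q$.

\subsection{The Soliton Lemma and the Ballistic Lemma}
\begin{lm}[Soliton Lemma]\label{lm:soliton}
At every time and for every weight $u$,
\[
\int\big(|\nabla E|^2-W\big)u\geq c\int D^2u-C\eps^2\int Qu .
\]
\end{lm}

Put $\tau=t_1-t$. The conjugate heat equation is
\begin{equation}\label{eq:conj}
\partial_\tau u=\Delta u-Vu .
\end{equation}
The volume form grows at rate $V$ in $\tau$. Hence, if $\varphi$ and its derivatives are bounded,
\begin{equation}\label{eq:dual}
\frac{d}{d\tau}\int\varphi u=\int(\partial_\tau\varphi+\Delta\varphi)u .
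\end{equation}

\begin{lm}[Ballistic Lemma]\label{lm:ballistic}
There is a universal $\Lambda\geq1$ with the following property. Let $u$ solve \eqref{eq:conj} and be a weight at each time, with bounds uniform in time. Then $J:=\int(q^2+\Lambda|p|^2)u$ satisfies
\[
\frac{dJ}{d\tau}\leq-c\int Qu+C\int D^2u .
\]
\end{lm}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:average}]
Let $r$ be the $g_{t_1}$-distance from a point and let $\rho=\sqrt{1+r^2}$. The derivatives of $\rho$ are bounded (see the proof of Proposition \ref{prop:busemann}), and $e^{-4\rho}$ is integrable by volume comparison. For $\eta>0$, solve \eqref{eq:conj} with
\[
u|_{\tau=0}=\psi^2+\eta e^{-4\rho}.
\]
More precisely, we take for $ue^{4\rho}$ the bounded solution of the corresponding linear parabolic equation, whose coefficients are bounded with all derivatives. On our compact time interval this solution lies between two positive constants and has bounded derivatives. So Lemma \ref{lm:ballistic} applies.

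Let $m=\int|E|^2u$. By \eqref{eq:E2}, \eqref{eq:dual} and the Soliton Lemma,
\[
\frac{dm}{d\tau}\geq c\int D^2u-C\eps^2\int Qu .
\]
Subtract $C_3\eps^2$ times the inequality of the Ballistic Lemma, with a universal $C_3$ chosen to cancel the last term. For small $\eps$ we obtain the monotonicity formula
\[
\frac{d}{d\tau}\big(m-C_3\eps^2J\big)\geq(c-C\eps^2)\int D^2u\geq0 .
\]
Since $J\geq0$ and $\int u$ is constant, it follows that at $\tau=0$,
\[
m\leq\|E(t_0)\|^2\int u+C_3\eps^2J .
\]
Integrating by parts and using \eqref{eq:preview}, we find
\begin{align*}
\frac J\Lambda\leq\int|\nabla f-H\xi|^2u&=\int\Big(\frac{|\nabla u|^2}{u}-(H^2+2H')u\Big)\\
&\leq\int\Big(\frac{|\nabla u|^2}{u}-4(1-C_2\eps)u\Big).
\end{align*}
At $\tau=0$, the Cauchy--Schwarz inequality gives $|\nabla u|^2/u\leq4|\nabla\psi|^2+16\eta e^{-4\rho}$. Letting $\eta\to0$ proves the theorem.
\end{proof}

\section{The defect of an almost hyperbolic flow}\label{sect:defect}

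\subsection{Structure equations}
Let $b(x,t)$ be smooth with $|\nabla b|=1$, and let $\xi=\nabla b$. We extend the prime to tensors as $\nabla_\xi$. It preserves horizontality, since $\nabla_\xi\xi=0$. For a horizontal tensor $U$, we write $\nh U$ and $\dv U$ for the covariant derivative and the divergence on the level surfaces of $b$, and $\hn U=(\nh U,U')$. We write $I$ for the horizontal identity and $U^\circ$ for the traceless part.

Let $\kappa$ be the Gauss curvature of the level surfaces, and put
\[
S=\nabla\xi,\qquad H=\tr S,\qquad \sigma=S^\circ,\qquad \chi=|S|^2-2 .
\]
Decompose $E=T+w\otimes\xi+\xi\otimes w+s\,\xi\otimes\xi$ with $T$ and $w$ horizontal. The Gauss, Codazzi and Riccati equations give
\begin{equation}\label{eq:GC}
T=(\kappa+2)I-S'-HS,\qquad w=\dv S-\nh H,\qquad s=-H'-\chi .
\end{equation}
In particular,
\begin{gather}
S'+S^2=I-T^\circ-\tfrac12sI,\label{eq:riccati}\\
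V=2\kappa+4-2H'-H^2-\chi,\qquad \ip TS=H(\kappa-\chi)-\tfrac12\chi' .\label{eq:V}
\end{gather}
The three components of $\nabla_\xi E$ are $T',w',s'$. For horizontal $X$, the three components of $\nabla_XE$ are
\begin{equation}\label{eq:nablaE}
\nh_XT+w\otimes SX+SX\otimes w,\quad \nh_Xw-(T-sI)SX,\quad Xs-2\ip w{SX}.
\end{equation}
So the Bianchi identity splits into
\begin{equation}\label{eq:bianchi}
\begin{aligned}
\dv T+w'+Hw+Sw&=\tfrac12\nh V,\\
\dv w+s'-\ip{T-sI}{S}&=\tfrac12V' .
\end{aligned}
\end{equation}
By \eqref{eq:GC} and \eqref{eq:V}, the second equation is equivalent to
\begin{equation}\label{eq:kappa}
\kappa'+H\kappa=\dv w .
\end{equation}
The components of the curvature tensor with exactly one entry $\xi$ are linear in $w$. Hence, with $*$ denoting a universal contraction,
\begin{equation}\label{eq:commute}
(\nh U)'(X)=\nh_X(U')-\nh_{SX}U+(w*U)(X).
\end{equation}
Finally, let $v=\nh(\partial_tb)$. Differentiating $|\nabla b|^2=1$ in time gives
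\begin{equation}\label{eq:v}
(\partial_tb)'=-s,\qquad v'+Sv=-\nh s .
\end{equation}

\subsection{A smooth Busemann function}
\begin{prop}\label{prop:busemann}
Every $\eps$-flow carries a smooth function $b(x,t)$ with $|\nabla b|=1$ and $|S-I|\leq C\eps$, such that all space and time derivatives of $db$ are bounded.
\end{prop}

\begin{proof}
Let $o_j\to\infty$ in $M$ and let $r_j(x,t)=\operatorname{dist}_{g_t}(o_j,x)$. By the Cartan--Hadamard theorem, $r_j$ is smooth for $x\neq o_j$, and the structure equations apply to it. We claim that every derivative of $dr_j$ is bounded on $\{r_j\geq1\}$, independently of $j$.

On $\{r_j=1\}$ this follows from bounded geometry. By Hessian comparison, $\frac12I\leq S\leq CI$ on $\{r_j\geq1\}$. By \eqref{eq:riccati} and \eqref{eq:commute}, the tensor $U=(\nh)^kS$ with $k\geq1$ satisfies $U'=-\mathcal SU+F$. Here $\mathcal S\geq\frac12$ is the sum of the actions of $S$ on the slots of $U$, and $F$ involves only derivatives of $E$ and fewer than $k$ derivatives of $S$. Integration along the rays from $o_j$ bounds $U$, by induction on $k$. Derivatives which involve $\xi$ are reduced to horizontal ones by the same two equations.

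For $\varphi=\partial_t^lr_j$ with $l\geq1$, the differentiated equation $|\nabla r_j|^2=1$ expresses $\varphi'$ through time derivatives of $g$ and through $d\partial_t^ir_j$ with $i<l$. By \eqref{eq:commute}, $(\nh)^k\varphi$ satisfies a damped equation of the same kind for $k\geq1$. Induction on $l$ and $k$ proves the claim.

Fix $x_*\in M$. A subsequence of $r_j(x,t)-r_j(x_*,t)$ converges smoothly on compact sets to a function $b$. Hessian comparison gives $|S-I|\leq C\eps$ in the limit.
\end{proof}

\subsection{The defect}
We fix such a function $b$ and write
\[
|\hn E|^2=|\hn T|^2+2|\hn w|^2+|\nabla s|^2 .
\]

\begin{defn}
The \emph{defect} is $D=|\hn E|+|\hn S|+|\chi|+|\kappa|+|v|$.
\end{defn}

The defect vanishes on the solitons \eqref{eq:soliton}. Note that $\sigma$ and $T$ are $O(\eps)$, but not $O(D)$. We will also use
\begin{equation}\label{eq:theta}
\theta:=\tr T-2|\sigma|^2=2\kappa-2\chi-H',\qquad D_0:=|\hn E|+|w|+|s|+|\theta| .
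\end{equation}
By \eqref{eq:GC} we have $D_0\leq CD$, and by \eqref{eq:nablaE} we have $D_0\leq C\eps$. Moreover,
\begin{equation}\label{eq:dtheta}
\nabla\theta=\nabla\tr T+O(\eps D).
\end{equation}

Let $u$ be a weight. If the function $\varphi$ and the horizontal vector field $F$ are bounded with bounded derivatives, the divergence theorem gives
\begin{equation}\label{eq:parts}
\int\varphi'u=\int q\varphi u,\qquad \int(\dv F)u=\int\ip Fp\,u .
\end{equation}
There are no boundary terms, since $M$ is complete and $u$ is integrable.

\begin{prop}\label{prop:defect}
We have $D\leq C\eps$, and for every weight $u$,
\[
\int D^2u\leq C\int D_0^2u+C\eps^2\int Qu .
\]
\end{prop}

\begin{proof}
Let $Y=|\hn S|^2+|v|^2+\chi^2$. Differentiating \eqref{eq:riccati} and using \eqref{eq:commute}, we get
\[
(|\hn S|^2)'\leq-(4-C\eps)|\hn S|^2+CD_0|\hn S| .
\]
The field $v$ satisfies \eqref{eq:v}. From $\chi=\frac12H^2+|\sigma|^2-2$ and \eqref{eq:GC} we obtain
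\begin{equation}\label{eq:chi}
\chi'=HH'+2\ip\sigma{\sigma'}=-H(\chi+s)+O(\eps|\hn S|).
\end{equation}
Together these give $Y'\leq-Y+CD_0^2$. The function $Y$ is bounded and the flow lines of $\xi$ are complete, so $Y\leq C\eps^2$.

Now integrate this differential inequality against $u$. By \eqref{eq:parts} and $|q|\leq\frac12+8q^4$,
\[
\int Yu\leq C\int D_0^2u+\int|q|Yu\leq C\int D_0^2u+\frac12\int Yu+C\eps^2\int q^4u .
\]
Since $2\kappa=\theta+\chi-s$, we have $D^2\leq C(Y+D_0^2)$. Both claims follow.
\end{proof}

This also establishes \eqref{eq:preview}.

\section{Proof of the Soliton Lemma}\label{sect:soliton}

The integrand $|\nabla E|^2-W$ vanishes on the solitons, and we expand it in the defect. A general term of size $\eps^2D$ could not be absorbed by $D^2$. We show that the terms which are linear in the defect integrate away, and that the quadratic terms form a sum of squares.

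\subsection{Negligible terms}
Call an expression $X$ \emph{negligible} if for every $\eta>0$ and every weight $u$,
\[
\Big|\int Xu\Big|\leq(\eta+C\eps)\int D^2u+C_\eta\eps^2\int Qu .
\]
We write $X\simeq Y$ if $X-Y$ is negligible.

\begin{lm}\label{lm:negligible}
The following are negligible:
\begin{enumerate}
\item[(i)] terms which are $O(\eps D^2)$;
\item[(ii)] $\dv F$, where $F$ is horizontal and $F=O(\eps D)$;
\item[(iii)] $\varphi'$, where $\varphi=O(D^2)$;
\item[(iv)] $a\kappa$, where $a=O(\eps^2)$ and $\nabla a=O(\eps D)$.
\end{enumerate}
Here $F$ and $\varphi$ are assumed to have bounded derivatives.
\end{lm}

\begin{proof}
Part (i) is clear. Parts (ii) and (iii) follow from \eqref{eq:parts}, because
\[
\eps D|p|\leq\eta D^2+C_\eta\eps^2|p|^2,\qquad D^2|q|\leq\eta D^2+C_\eta\eps^2q^4 .
\]
For (iv), multiply \eqref{eq:kappa} by $\varphi/H$ and use \eqref{eq:parts}. This gives
\[
\Big|\int\varphi\Big(1+\frac qH\Big)\kappa u\Big|\leq C\int D\big(|\nabla\varphi|+|\varphi|D+|\varphi||p|\big)u .
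\]
Take $\varphi=a(1-q/H)$. Since $|q|\leq1+q^2$ and $D\leq C\eps$, the bracket on the right is at most
\[
C(1+|q|)(\eps D+\eps^2|p|)+C\eps^2|\nabla q|\leq C\big(\eps D+\eps^2\sqrt Q\big).
\]
On the left, $\varphi(1+q/H)\kappa=a\kappa+O(\eps^2Dq^2)$. Hence
\[
\Big|\int a\kappa u\Big|\leq C\int\big(\eps D^2+\eps^2D\sqrt Q\big)u,
\]
which proves (iv).
\end{proof}

\subsection{Cancellation of the linear terms}
Square \eqref{eq:nablaE} and sum over a horizontal orthonormal frame $e_1,e_2$. Since $S=I+O(\eps)$,
\begin{align*}
|\nabla E|^2={}&|\hn E|^2+2|(T-sI)S|^2-4\sum_i\ip{\nh_{e_i}w}{(T-sI)Se_i}\\
&+4\ip w{\dv T-\nh s}+10|w|^2+O(\eps D^2).
\end{align*}
Apply Lemma \ref{lm:negligible} (ii) to $F=S(T-sI)w$. It shows that the third term is $\simeq4\ip w{\dv T-\nh s}$. Also $W(E)=W(T\oplus s)+4|w|^2+O(\eps D^2)$. Therefore
\begin{equation}\label{eq:first}
|\nabla E|^2-W\simeq|\hn E|^2+8\ip w{\dv T-\nh s}+6|w|^2+\cA,
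\end{equation}
where $\cA=2|(T-sI)S|^2-W(T\oplus s)$.

\begin{lm}\label{lm:algebra}
We have $\cA=8|\sigma|^2(\det S)\kappa+2\theta^2+4s^2+O(\eps D^2)$.
\end{lm}

\begin{proof}
By \eqref{eq:GC} and $H^2=4+2\chi-2|\sigma|^2$, we may regard $\cA$ as a universal smooth function of the independent variables $\sigma$ and $z=(\chi,S',\kappa)$. We first show that on $\{z=0\}$,
\begin{equation}\label{eq:dA}
\cA=0,\qquad d\cA=8|\sigma|^2(\det S)\,d\kappa .
\end{equation}
Use a frame in which $S=\operatorname{diag}(\alpha,\beta)$. The off-diagonal entry of $T$ vanishes when $S'=0$ and enters $\cA$ only through its square, so we may ignore it. If $T_1,T_2$ are the diagonal entries, then $V=T_1+T_2+s$ and
\begin{align*}
\cA={}&2\alpha^2(T_1-s)^2+2\beta^2(T_2-s)^2\\
&+2(2-V)(T_1T_2+sT_1+sT_2)+12sT_1T_2 .
\end{align*}
Put $\omega=\alpha-\beta$, so that $\omega^2=2|\sigma|^2$. On $\{z=0\}$ we have
\[
T_1=-\beta\omega,\qquad T_2=\alpha\omega,\qquad s=0,\qquad V=\omega^2=2-2\alpha\beta .
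\]
Substituting these values gives $\cA=0$ and
\[
\frac{\partial\cA}{\partial T_1}=\frac{\partial\cA}{\partial T_2}=-\frac{\partial\cA}{\partial s}=2\alpha\beta\omega^2 .
\]
A variation of $S'$ leaves $T_1+T_2-s$ unchanged, by \eqref{eq:GC}, and so contributes nothing. The derivative in $\kappa$ is $4\alpha\beta\omega^2$.

It remains to vary $\chi$, which we do by multiplying $\alpha^2$ and $\beta^2$ by $1+\mu$. Then $\partial_\mu T_i=T_i-2$ and $\partial_\mu s=-2$ at $\mu=0$, so
\[
\partial_\mu\cA=2\alpha\beta\omega^2(V-2)+4\alpha^2\beta^2\omega^2=0 .
\]
This proves \eqref{eq:dA}.

When $\sigma=0$, the quantities $T$, $s$ and $S-I$ are $O(|z|)$ and $\tr T=\theta$. In this case
\[
\cA=2|T-sI|^2-2\big(|T|^2+s^2-V^2\big)+O(|z|^3)=2\theta^2+4s^2+O(|z|^3).
\]
Both $\theta$ and $s$ are linear functions of $z$ alone. Taylor's theorem in $z$ now gives the asserted formula with error $O(|\sigma||z|^2+|z|^3)=O(\eps D^2)$.
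\end{proof}

The term with $\kappa$ is negligible by Lemma \ref{lm:negligible} (iv). So \eqref{eq:first} becomes
\begin{equation}\label{eq:B}
|\nabla E|^2-W\simeq\cB:=|\hn E|^2+8\ip w{\dv T-\nh s}+6|w|^2+2\theta^2+4s^2 .
\end{equation}

\subsection{A sum of squares}
The form $\cB$ is not positive pointwise. We rewrite it with the following quantities, which are suggested by Koiso's identity for $e^{-b}E$:
\begin{align*}
Z_1&=T'-sI-\nh w, & Z_2&=w'+w-\nh s,\\
Z_3&=\dv T-\nh\tr T+w, & Z_4&=\curl w,\\
Z_5&=\dv T+w'+2w, & Z_6&=\dv w+s'+s-\theta,
\end{align*}
and $Z_7=\theta+s$. Here $\curl w=\nh_1w_2-\nh_2w_1$.

\begin{lm}\label{lm:squares}
We have $\cB\simeq\sum_i|Z_i|^2$, and
\[
|w|+|s|+|\theta|\leq C\sum_i|Z_i|+C\eps D .
\]
\end{lm}

\begin{proof}
Expanding the squares gives
\begin{align*}
\sum_i|Z_i|^2={}&|T'|^2+|\dv T|^2+|\dv T-\nh\tr T|^2+|\nabla s|^2\\
&+2|w'|^2+|\nh w|^2+(\dv w)^2+(\curl w)^2\\
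&+6|w|^2+2\theta^2+4s^2\\
&+2\ip{\dv T}{w'+3w}-2\ip{T'}{\nh w}\\
&-2\ip{\nh s}{w'+w}+2s'\dv w+4s\dv w\\
&-2\theta\dv w-2\ip{\nh\tr T}{w}\\
&+6\ip w{w'}+2ss'-2s\tr T'-2s'\theta .
\end{align*}
The Ricci identity on the level surfaces gives
\begin{align*}
|\nh T|^2&=|\dv T|^2+|\dv T-\nh\tr T|^2-2\kappa|T^\circ|^2+\dv(T*\nh T),\\
|\nh w|^2&=(\dv w)^2+(\curl w)^2-\kappa|w|^2+\dv(w*\nh w).
\end{align*}
In each of these, the last two terms are negligible by Lemma \ref{lm:negligible}. So the first two lines of the expansion are $\simeq|\hn E|^2$.

Let $U=T$ or $U=sI$. By \eqref{eq:commute}, $\dv(U')=(\dv U)'+\dv U+O(\eps D)$. Using Lemma \ref{lm:negligible} (ii) and then (iii), we get
\[
\ip{U'}{\nh w}\simeq-\ip{\dv(U')}{w}\simeq\ip{\dv U}{w'-w}.
\]
Also $s\dv w\simeq-\ip{\nh s}w$. Hence the fourth line is $\simeq8\ip{\dv T}w$ and the fifth is $\simeq-8\ip{\nh s}w$. By \eqref{eq:dtheta}, the last two lines add up to
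\[
-2\dv(\theta w)+\big(3|w|^2+s^2-2s\theta\big)'+O(\eps D^2)\simeq0 .
\]
This proves the first claim.

For the second claim, \eqref{eq:GC}, \eqref{eq:V} and \eqref{eq:chi} give
\[
\ip{T-sI}S=H\kappa+HH'-\tfrac12\chi'=2\kappa+H'+O(\eps D)=\theta-2s+O(\eps D).
\]
Thus \eqref{eq:bianchi} says that
\[
Z_5=\tfrac12\nh V-w+O(\eps D),\qquad Z_6=\tfrac12V'-s+O(\eps D).
\]
Directly from the definitions, $Z_2+Z_3=Z_5-\nh V$ and $\tr Z_1=V'-Z_6-Z_7$. Eliminating $\nabla V$, we find
\[
-2w=Z_2+Z_3+Z_5+O(\eps D),\qquad 2s=\tr Z_1-Z_6+Z_7+O(\eps D).
\]
Finally, $\theta=Z_7-s$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Lemma \ref{lm:soliton}]
By \eqref{eq:B}, $\cB\geq\frac12|\hn E|^2-C|w|^2$. For a small universal $\lambda>0$, Lemma \ref{lm:squares} therefore gives
\[
|\nabla E|^2-W\simeq\lambda\cB+(1-\lambda)\sum_i|Z_i|^2\geq cD_0^2-C\eps^2D^2 .
\]
Integrate against $u$ and apply Proposition \ref{prop:defect}. For every $\eta>0$ we get
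\[
\int\big(|\nabla E|^2-W\big)u\geq(c-\eta-C\eps)\int D^2u-C_\eta\eps^2\int Qu .
\]
Take $\eta=c/2$ and $\eps$ small.
\end{proof}

\section{Proof of the Ballistic Lemma}\label{sect:ballistic}

By \eqref{eq:conj}, $\partial_\tau f=\Delta f-|\nabla f|^2+V$. Let $\cL=\partial_\tau-\Delta+2\nabla f\cdot\nabla$. Since $\int(\Delta\varphi)u=\int\ip{\nabla f}{\nabla\varphi}u$, we can write \eqref{eq:dual} as
\begin{equation}\label{eq:L}
\frac d{d\tau}\int\varphi u=\int(\cL\varphi)u .
\end{equation}
The horizontal, mixed and normal components of $\nabla^2f$ are
\begin{equation}\label{eq:hess}
\nh p+f'S,\qquad p'=\nh(f')-Sp,\qquad f'' .
\end{equation}

\subsection{The normal component}
Recall that $\partial_\tau g=2E$. Bochner's formula for $f'=\ip{\nabla f}{\nabla b}$ gives
\begin{align*}
\cL(f')={}&V'-2(E+\Ric)(\nabla f,\xi)+\ip{\nabla f}{\nabla(\partial_\tau b-H)}\\
&-2\ip{\nabla^2f}S+2\ip{Sp}p .
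\end{align*}
By \eqref{eq:v}, $\nabla\partial_\tau b=s\xi-v$. Using \eqref{eq:hess} and $s=-H'-\chi$, we obtain
\begin{equation}\label{eq:Lf}
\begin{aligned}
\cL(f')={}&V'+(2H'+\chi)f'-\ip p{4w+v+\nh H}\\
&-2\ip{\nh p}S+2\ip{Sp}p .
\end{aligned}
\end{equation}
By the Bianchi identity, $\partial_t(\Delta b)=2\ip E{\nabla^2b}+\Delta\partial_tb$. With \eqref{eq:V}, this becomes
\[
\partial_tH=2\ip TS+\dv v-s'-Hs=H''+HH'-H\chi+2H\kappa+\dv v .
\]
Since $\Delta H=H''+HH'+\dv\nh H$, it follows that
\begin{align*}
\cL H={}&-2H''-2HH'+H\chi-2H\kappa-\dv(v+\nh H)\\
&+2f'H'+2\ip p{\nh H}.
\end{align*}
Subtract this from \eqref{eq:Lf}. Insert $V'=2\kappa'-2H''-2HH'-\chi'$ and then use \eqref{eq:kappa}. With $F=2w+v+\nh H-2Sp$, the result is
\[
\cL q=\chi q-\chi'+\dv F-\ip Fp+O(D|p|).
\]
The main terms are weighted divergences, which is why no term $qD$ will arise. Indeed, \eqref{eq:L} and \eqref{eq:parts} give
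\begin{equation}\label{eq:Jq}
\begin{aligned}
\frac d{d\tau}\int q^2u&=\int\Big(-2|\nabla q|^2+2\chi q'-2\ip F{\nh q}+O(D|p||q|)\Big)u\\
&\leq-\int|\nabla q|^2u+C\int\big(|p|^2+D^2+D\sqrt Q\big)u .
\end{aligned}
\end{equation}

\subsection{The horizontal component}
Bochner's formula also gives
\[
\cL|\nabla f|^2=-2|\nabla^2f|^2+4|\nabla f|^2-4E(\nabla f,\nabla f)+2\ip{\nabla f}{\nabla V}.
\]
We subtract $\cL(f'^2)=2f'\cL(f')-2|\nabla(f')|^2$, using \eqref{eq:hess} and \eqref{eq:Lf}. The terms with $f'^2$ cancel because $s=-H'-\chi$. Writing $y=p'+Sp$, we are left with
\begin{align*}
\cL|p|^2={}&-2|\nh p|^2-4|p'|^2+2|y|^2+4|p|^2-4\ip{Tp}p\\
&-4(H+q)\ip{Sp}p+2\ip p{\nh V+(H+q)(v+\nh H)}.
\end{align*}
The last term is $O(D\sqrt Q)$. By \eqref{eq:parts}, under the integral we may replace $q\ip{Sp}p$ by
\[
\ip{Sp}p'=2\ip y{Sp}-2|Sp|^2+\ip{S'p}p .
\]
Now substitute $p'=y-Sp$. The terms $\ip y{Sp}$ cancel, and the remaining quadratic form in $p$ is
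\[
4|Sp|^2+4|p|^2-4\ip{(HS+T+S')p}p=O(\eps|p|^2).
\]
Therefore
\begin{equation}\label{eq:Jp}
\frac d{d\tau}\int|p|^2u\leq-2\int\big(|\nh p|^2+|y|^2\big)u+C\int\big(\eps|p|^2+D\sqrt Q\big)u .
\end{equation}

\subsection{Conclusion}
\begin{proof}[Proof of Lemma \ref{lm:ballistic}]
Let $N_0=\int|\nabla q|^2u$ and $N_1=\int(|\nh p|^2+|y|^2)u$. By \eqref{eq:parts},
\[
\int q^4u=3\int q^2q'u,\qquad\int|p|^4u=\int\dv(|p|^2p)u\leq4\int|p|^2|\nh p|u .
\]
The Cauchy--Schwarz inequality gives $\int q^4u\leq9N_0$ and $\int|p|^4u\leq16N_1$.

Applying \eqref{eq:parts} to $\varphi=|p|^2$ gives
\[
2\int\ip{Sp}pu=\int\big(2\ip py-q|p|^2\big)u .
\]
Since $S=I+O(\eps)$, we conclude that for every $\eta>0$,
\begin{equation}\label{eq:p2}
\int|p|^2u\leq C\int\big(|y|^2+q^2|p|^2\big)u\leq\eta N_0+C_\eta N_1 .
\end{equation}
In particular, $\int Qu\leq C(N_0+N_1)$.

If $\Lambda\geq1$ and $\Lambda\eps\leq1$, then \eqref{eq:Jq} and \eqref{eq:Jp} yield
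\[
\frac{dJ}{d\tau}\leq-N_0-2\Lambda N_1+C\int|p|^2u+C\Lambda\int\big(D^2+D\sqrt Q\big)u,
\]
with $C$ independent of $\Lambda$. By \eqref{eq:p2}, we can fix a universal $\Lambda$ such that the third term is at most $\frac12N_0+\Lambda N_1$. For $\eps\leq1/\Lambda$ we then have
\[
\frac{dJ}{d\tau}\leq-c\int Qu+C\int\big(D^2+D\sqrt Q\big)u .
\]
Young's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:liouville}}

Let $K_\tau$ be the heat kernel of $\HH$ centered at a fixed point, let $\psi_\tau=\sqrt{K_\tau}$, and put
\[
m(\tau)=\int|h(-\tau)|^2K_\tau .
\]
We show that $m$ decays at least like $\tau^{-1}$, and that it cannot decay faster than $\tau^{-1/2}$ unless it vanishes. By Proposition \ref{prop:heat}, for $\tau\geq4$,
\begin{equation}\label{eq:super}
\Delta\psi_\tau+\psi_\tau\geq-a(\tau)\psi_\tau,\qquad a(\tau):=\frac1{4\tau}+\frac4{\tau^2}.
\end{equation}
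The function $\psi_\tau$ and its derivatives have Gaussian decay. After a cutoff we may therefore use it in \eqref{eq:hardy}, which gives
\begin{equation}\label{eq:upper}
m(\tau)\leq-A\int\psi_\tau(\Delta\psi_\tau+\psi_\tau)\leq Aa(\tau).
\end{equation}
On the other hand, \eqref{eq:koiso} applies to the traceless tensor $\psi_\tau h$. Thus
\begin{align*}
\frac12\frac{dm}{d\tau}&=\int\big(|\nabla h|^2-2|h|^2\big)\psi_\tau^2\\
&=\int\Big(|\nabla(\psi_\tau h)|^2+(\psi_\tau\Delta\psi_\tau-2\psi_\tau^2)|h|^2\Big)\\
&\geq\int\psi_\tau(\Delta\psi_\tau+\psi_\tau)|h|^2\geq-a(\tau)m .
\end{align*}
Integrating, we get $m(\tau)\geq c(\tau_0/\tau)^{1/2}m(\tau_0)$ for $\tau\geq\tau_0\geq4$. Comparing with \eqref{eq:upper} as $\tau\to\infty$ shows that $m(\tau_0)=0$. Hence $h=0$ for $t\leq-4$. Since $(\partial_t-\Delta)|h|^2\leq4|h|^2$ and $h$ is bounded, the maximum principle gives $h=0$ for all $t\leq0$. \qed

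\appendix

\section{The square root of the heat kernel}\label{app:heat}

The heat kernel of $\HH$, as a function of the distance $r$ from its center, is \cite{DM}
\[
K_\tau=(4\pi\tau)^{-3/2}\frac r{\sinh r}\exp\Big(-\tau-\frac{r^2}{4\tau}\Big).
\]
Its mass lies on the main annulus $r=2\tau+O(\sqrt\tau)$, compare the appendix of \cite{LM}. The estimate below is asymptotically an equality at the center of this annulus. The value of its leading coefficient matters, since the proof of Theorem \ref{thm:liouville} needs a number smaller than $1/2$.

\begin{prop}\label{prop:heat}
The function $\psi_\tau=\sqrt{K_\tau}$ satisfies \eqref{eq:super} for all $\tau\geq4$.
\end{prop}

\begin{proof}
In this proof a prime denotes $d/dr$. A radial function $\psi$ satisfies $\Delta\psi+\psi=(\psi\sinh r)''/\sinh r$. So, with $\ell=\log(\psi_\tau\sinh r)$, we must show that $\ell''+\ell'^2\geq-a(\tau)$. We have
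\[
\ell'=\frac12\Big(\frac1r+\coth r\Big)-\frac r{4\tau},\qquad
\ell''=-\frac1{2r^2}-\frac1{2\sinh^2r}-\frac1{4\tau}.
\]
If $r\geq\tau/2$, then already $\ell''\geq-r^{-2}-(4\tau)^{-1}\geq-a(\tau)$.

If $r\leq\tau/2$, we drop the term $(r/4\tau)^2$ from $\ell'^2$ and get
\[
\ell''+\ell'^2+\frac1{4\tau}\geq\frac14\Big(1+\frac{2\coth r}r-\frac1{r^2}-\frac1{\sinh^2r}\Big)-\frac{1+r\coth r}{4\tau}.
\]
Since $1\leq r\coth r\leq1+r$ and $\sinh r\geq r$, the right side is at least $\frac14-\frac{2+r}{4\tau}\geq0$.
\end{proof}

\end{document}
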